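\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mg}{mar}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\depth}{depth}

\begin{document}

\title{Polynomial time codes for two edits\\ with asymptotically optimal redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A code of length $N$ that corrects two deletions needs $2\log N-O(1)$ bits of redundancy. The best published explicit codes use about $4\log N$ bits, and codes with about $3\log N$ bits are known to exist. We construct codes with redundancy $(2+o(1))\log N$ and deterministic polynomial time encoding and decoding. They work over every fixed alphabet and correct any two insertions, deletions, substitutions, or bounded bursts of these. For every fixed number $t$ of such errors, the same method gives polynomial time codes with redundancy $(2t-1+o(1))\log N$, which is below the greedy bound.
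\end{abstract}

\section{Introduction}

We study explicit and efficient codes against a constant number of worst-case synchronization errors. Fix an alphabet $\Sigma$ of size $q\ge2$. A \emph{$b$-edit} replaces a substring of length at most $b$ by a word of length at most $b$, where either may be empty. Insertions, deletions and substitutions are $1$-edits, and adjacent transpositions are $2$-edits. A code $\mathcal C\subseteq\Sigma^N$ \emph{corrects $t$ $b$-edits} if no word can be reached from two different codewords by at most $t$ $b$-edits each. Its \emph{redundancy} is $N\log q-\log|\mathcal C|$ bits. We call a family of codes \emph{explicit and efficient} if deterministic algorithms construct, encode and decode it in time $\poly(N)$.

Levenshtein \cite{Lev66,Lev02} showed that the least redundancy needed against $t$ deletions lies between $t\log N-O(1)$ and $2t\log N+O(1)$. The first bound comes from sphere packing and the second from a greedy search. The same factor of two appears in the rate of the greedy inner code that Guruswami and Li \cite{GL} use for the deletion channel. For $t=1$, the Varshamov--Tenengolts codes meet the lower bound \cite{VT,Lev66}.

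Progress for $t\ge2$ came much later. Brakensiek, Guruswami and Zbarsky \cite{BGZ} gave the first efficient codes with redundancy $O_t(\log N)$. For two binary deletions, the coefficient of $\log N$ was then lowered to $8$ by Gabrys and Sala \cite{GS}, to $7$ by Sima, Raviv and Bruck \cite{SRB}, and to $4$ by Guruswami and H{\aa}stad \cite{GH}. Three recent works \cite{BWHV,GSY,XC} reach the greedy coefficient $2t$ in polynomial time for every fixed $t$. En Gad \cite{EnGad} proved non-explicitly that the coefficient $2t-1$ is possible, even for $b$-edits. Xie and Chen \cite{XC} ask whether En Gad's bound can be attained efficiently, and whether explicit codes can match the packing bound to leading order for $t\ge2$.

Our main result answers the second question for $t=2$. Throughout, let
\[
\eps(N)=\frac{\log\log\log N}{\log\log N}.
\]

\begin{theorem}\label{thm:two}
Fix $q\ge2$ and $b\ge1$. There is an explicit and efficient family of $q$-ary codes, one for each large length $N$, that correct two $b$-edits and have redundancy at most
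\[
2\log N+O\bigl(\eps(N)^{1/3}\log N\bigr)=(2+o(1))\log N .
\]
\end{theorem}

By the packing bound, the coefficient $2$ cannot be improved, even for deletions alone and with no limit on computation. We also answer the first question to leading order, for every $t$.

\begin{theorem}\label{thm:all}
Fix $q\ge2$, $b\ge1$ and $t\ge2$. There is an explicit and efficient family of $q$-ary codes, one for each large length $N$, that correct $t$ $b$-edits and have redundancy at most $(2t-1)\log N+O(\eps(N)\log N)$.
\end{theorem}

We do not determine the optimal coefficient for $t\ge3$. Our running times are polynomials of very large degree, so the codes are of theoretical interest only.

\subsection{Some other related work}

Against $t$ substitutions, binary BCH codes attain the coefficient $t$. Over general alphabets even this problem is open. Improving on \cite{YD}, Yekhanin \cite{Yek} recently obtained redundancy $(d-3)\log N+O(\sqrt{\log N})$ for every fixed Hamming distance $d\ge4$ and every fixed alphabet. His coefficient is optimal for two substitutions, and his theorem is the closest earlier result to our Lemma~\ref{lem:four}. We need a statement that also allows a growing alphabet and bursts that are not aligned to any grid.

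Many constructions turn synchronization errors into substitutions. Buffers \cite{GL} and synchronization strings \cite{HS} do so by writing positional information into the codeword, at a cost linear in $N$. Other codes cut the word at patterns that occur in it anyway \cite{BGZ}, or hash it at many scales \cite{CJLW,Haeupler}. These methods lose at least a constant factor in the redundancy when $t$ is fixed. Our reduction has an additive cost of $o(\log N)$.

The reduction rests on a rounding procedure whose whole output is unchanged by every small perturbation of a given input. Noise-resistant rounding was studied by Kindler, O'Donnell, Rao and Wigderson \cite{KORW}, following Raz \cite{Raz} and using correlated sampling \cite{Holenstein}. Their scheme takes time exponential in the dimension. We apply correlated sampling only in logarithmic dimension and compose the results along a tree.

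\subsection{Our construction approach}

We reduce edits to the following problem about substitutions.

\begin{definition}
An \emph{$(N,Q,r)$-sketch} is a map $H:[Q]^N\to[R]$ such that $H(a)\ne H(a')$ whenever the distinct words $a,a'$ agree outside a union of $r$ intervals of length two. Its \emph{size} is $\log R$.
\end{definition}

\begin{theorem}\label{thm:reduction}
Fix $q,b,t$. For every large $N$ there is an integer $Q$, with $\log N\le Q\le N^{O(\eps(N))}$, for which the following holds. Every $(N,Q,2t)$-sketch $H$ of size $\log R=O(\log N)$ yields a $q$-ary code of length $N$ that corrects $t$ $b$-edits and has redundancy at most
\[
\log R+O(\log N/\log\log N).
\]
If $H$ is computable in time $\poly(N)$, the code is explicit and efficient.
\end{theorem}

To prove this, we cut a word into short numbered blocks so that each edit changes at most two consecutive blocks. The difficulty is the numbering. If we cut at occurrences of a pattern, then one edit can create an occurrence and renumber all later blocks. We therefore give each potential cut a \emph{strength}, which depends on a long window and barely moves under an edit. We then round the strengths to an actual set of cuts, in such a way that all confusable words get \emph{exactly the same set}. These steps use random seeds, which are stored in the codeword. Following \cite{BWHV,XC}, we recover nearly all of their cost by letting the choice of seeds carry part of the message.

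For Theorem~\ref{thm:two} we then need an $(N,Q,4)$-sketch of size $(2+o(1))\log N$. We combine the convexity argument of Behrend \cite{Behrend} with a parabola, as Ruzsa \cite{Ruzsa} does for linear equations in four variables. Convexity applies only when one coefficient of the equation has the opposite sign to all the others, and integer weights cannot arrange this for every error pattern. Our weights are polynomials in a variable $X$, and it is enough that the signs are right on \emph{some} interval of real values of $X$.

\section{Preliminaries}

\textbf{General notation.} Logarithms have base $2$, and $[m]=\{1,\dots,m\}$. We take $\Sigma=\{0,\dots,q-1\}$. The numbers $q,b,t$ are fixed, implied constants may depend on them, and $N$ is sufficiently large. We put $r=2t$ and $e=2tb$.

\medskip\noindent
\textbf{Words.} We write $x[i,j)$ for $x_i\cdots x_{j-1}$. For words $w,w'$ of equal length, $\dist(w,w')$ is their length minus the length of a longest common subsequence. Two words of equal length are \emph{close} if they can be written as
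\begin{equation}\label{eq:close}
x=w_0y_1w_1\cdots y_sw_s,\qquad x'=w_0y'_1w_1\cdots y'_sw_s,
\end{equation}
with $s\le r$, $\sum_i|y_i|\le e$ and $\sum_i|y'_i|\le e$. Empty factors are allowed. The following facts are proved in Appendix~\ref{app:words}.

\begin{lemma}\label{lem:words}
Let $x,x'$ have equal length.
\begin{enumerate}
\item[(a)] If some word can be reached from both by at most $t$ $b$-edits, they are close.
\item[(b)] If $xw$ and $x'w$ are close, so are $x$ and $x'$.
\item[(c)] If $x,x'$ are close, then $\dist(x[i,j),x'[i,j))\le3e$ for all $i\le j$.
\end{enumerate}
\end{lemma}

For short words we use the syndrome compression idea of \cite{SGB}.

\begin{lemma}\label{lem:color}
For $\ell\ge2$ there is a map $\chi$ on words of length at most $\ell$, with $\ell^{O(1)}$ values and computable in time $\ell^{O(1)}$, with the following property. If $\chi(w)=\chi(w')$, then $|w|=|w'|$, and either $w=w'$ or $\dist(w,w')>3e$.
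\end{lemma}
\begin{proof}
Read words as integers in base $q$. There are $\ell^{O(1)}$ words $w'\ne w$ with $\dist(w,w')\le3e$, and each difference $w-w'$ has at most $\ell\log q$ prime factors. So the least prime $p$ that divides none of these differences is $\ell^{O(1)}$. Put $\chi(w)=(|w|,p,w\bmod p)$.
\end{proof}

\noindent
\textbf{Derandomization.} We use small-bias spaces and expander walks in the following forms.

\begin{lemma}[\cite{NN,AGHP}]\label{lem:bias}
For a finite set $Y$ and $\eta>0$, one can construct in time $\poly(|Y|/\eta)$ a family of maps $\psi:Y\to\{\pm1\}$, indexed by seeds of $O(\log(|Y|/\eta))$ bits, that has \emph{bias} $\eta$. This means that $|\E\prod_{y\in Y'}\psi(y)|\le\eta$ for every nonempty $Y'\subseteq Y$.
\end{lemma}

\begin{lemma}[\cite{AKS}; see \cite{HLW}]\label{lem:walk}
From a uniform seed of $O(\ell+K)$ bits, one can compute in polynomial time $K$ strings in $\{0,1\}^\ell$, each uniformly distributed, with the following property. For any fixed subset of $\{0,1\}^\ell$ of density at least $1/50$, the probability that all $K$ strings miss it is at most $0.99^K$.
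\end{lemma}

In the next lemma the variables are ordered, and the \emph{last variable} of an affine form is the last one with a nonzero coefficient.

\begin{lemma}\label{lem:greedy}
Consider a list of nonconstant affine forms over $\mathbb Q$ or over a prime field with more than $Pf$ elements. Suppose that each form has at most $f$ forbidden values and that each variable is the last variable of at most $P$ forms. Then a greedy search finds an assignment with values in $\{0,\dots,Pf\}$ at which no form takes a forbidden value.
\end{lemma}
\begin{proof}
Assign the variables in order. At each step the forms ending in the current variable exclude at most $Pf$ values.
\end{proof}

\section{Efficient codes for edits from sketches for bursts}

This section proves Theorem~\ref{thm:reduction}. We first give the rounding procedure and the rule for cutting a word, and then assemble the code.

\subsection{Stable rounding}\label{sec:round}

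The input is a vector $c\in\{0,\dots,M\}^U$, where $U$ is large. We want a set $Z\subseteq[U]$ with
\begin{equation}\label{eq:sandwich}
\{\omega:c_\omega=M\}\subseteq Z\subseteq\{\omega:c_\omega>0\}
\end{equation}
that does not change when $c$ moves by less than $M/F$ in $\ell_1$ norm, for some $F=U^{o(1)}$. Put
\[
K=\lceil100\log U\rceil,\quad
\kappa=\Bigl\lfloor\frac{\log U}{\log K}\Bigr\rfloor,\quad
h=\Bigl\lceil\frac{\log U}{\log\kappa}\Bigr\rceil,\quad
A=\lceil\log(8\kappa K)\rceil,\quad F=2(2A)^h .
\]
Then $K^\kappa\le U$, $h=O(\log U/\log\log U)$, and $F=U^{O(\eps(U))}$. Let $M_\ell=\frac12M(2A)^{-\ell}$, so that $M_h=M/F$.

Place the coordinates at the leaves of a complete $\kappa$-ary tree of height $h$, padding $c$ with zeros. Every node $v$ has $K$ \emph{options}. Option $\rho\in[K]$ at a node of height $\ell$ has a \emph{margin} $\mg_v(\rho)\in[0,M_\ell]$. If the margin is positive, the option also has an \emph{output}, which is a set of leaves below $v$.

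At a leaf $\omega$, option $1$ has margin $\min(M_0,c_\omega)$ and output $\{\omega\}$. The other options have margin $\min(M_0,M-c_\omega)$ and output $\emptyset$. Thus some option has margin $M_0$.

The options at inner nodes are given by rules. Let $G=2\kappa A+4=O(\log U)$, and identify $[K]^\kappa$ with a subset of $\F_{2^G}$. A \emph{rule} is specified by two elements $a_0,a_1\in\F_{2^G}$. It is the function $g$ that sends $\tau\in[K]^\kappa$ to the number of leading zeros in the $G$-bit string $a_1\tau+a_0$. For a uniform rule, the values $g(\tau)$ are pairwise independent, and $\Pr[g(\tau)\ge i]=2^{-i}$ for integers $0\le i\le G$.

For each height $\ell\in[h]$, a seed $s_\ell$ of $O(\log U)$ bits specifies $K$ rules through Lemma~\ref{lem:walk}. Let $v$ have height $\ell$ and children $v_1,\dots,v_\kappa$, and let $g$ be the $\rho$th of these rules. For $\tau\in[K]^\kappa$ define
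\begin{align*}
\score(\tau)&=\sum_{j=1}^\kappa\mg_{v_j}(\tau_j)+2M_\ell\,g(\tau),\\
\val(\tau)&=\min\Bigl\{M_\ell,\ \min_j\mg_{v_j}(\tau_j),\ \tfrac12\min_{\tau'\ne\tau}\bigl(\score(\tau)-\score(\tau')\bigr)\Bigr\},
\end{align*}
and set $\mg_v(\rho)=\max\{0,\max_\tau\val(\tau)\}$. At most one $\tau$ has positive value. If there is one, the output of option $\rho$ at $v$ is the union over $j$ of the outputs of option $\tau_j$ at $v_j$. All margins and outputs can be computed from the leaves upward in time $\poly(U,\log M)$.

\begin{lemma}\label{lem:stable}
Fix $s_1,\dots,s_h$. Suppose that on input $c$, option $\rho$ at the root has margin $M_h$ and output $Z$. Then \eqref{eq:sandwich} holds. On every input $c'$ with $\|c-c'\|_1<M/F$, the same option has positive margin and the same output $Z$.
\end{lemma}
\begin{proof}
The set $Z$ is a union of outputs of leaf options with positive margin, one for each leaf. This gives \eqref{eq:sandwich}.

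Let $\delta_v$ be the sum of $|c_\omega-c'_\omega|$ over the leaves below $v$. We claim that every value and margin at $v$ changes by at most $\delta_v$ when $c$ is replaced by $c'$. This is clear at leaves. At an inner node, each score changes by at most $\sum_j\delta_{v_j}=\delta_v$, by induction. So does half of a difference of scores, and taking minima and maxima preserves the bound.

It follows by a second induction that an option with $\mg_v(\rho)>\delta_v$ keeps its output. At a leaf the output depends only on the option. At an inner node, the selected tuple $\tau$ still has positive value on $c'$, so it is still selected. Also $\mg_{v_j}(\tau_j)\ge\val(\tau)>\delta_v\ge\delta_{v_j}$, so the selected options at the children keep their outputs. Apply this at the root.
\end{proof}

Given $c$ and $s_1,\dots,s_{\ell-1}$, call $s_\ell$ \emph{admissible} if every node of height $\ell$ has an option of margin $M_\ell$. The next lemma is what makes the tree useful. Each level merges $\kappa$ nodes, yet the margin shrinks only by the factor $2A=O(\log\kappa)$. Its proof combines exponential weights, as in \cite{MT}, with the isolation argument of \cite{VV}.

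\begin{lemma}\label{lem:isolate}
If $s_1,\dots,s_{\ell-1}$ are admissible for $c$, then so are at least half of the choices of $s_\ell$.
\end{lemma}
\begin{proof}
Fix a node $v$ of height $\ell$. We show that a uniform rule gives it margin $M_\ell$ with probability at least $3/128>1/50$. There are at most $U$ such nodes and $0.99^K\le1/(2U)$, so Lemma~\ref{lem:walk} and a union bound then finish the proof.

Put $\mu=2M_\ell$, so that $M_{\ell-1}=A\mu$. Define
\[
y(\tau)=\sum_{j}\Bigl(A-\frac{\mg_{v_j}(\tau_j)}\mu\Bigr),\qquad
D(\tau)=\lceil y(\tau)\rceil\in\{0,\dots,\kappa A\},\qquad
\Omega=\sum_\tau2^{-D(\tau)}.
\]
Every child has an option of margin $A\mu$, so $1\le\Omega\le K^\kappa$.

Call $\tau$ \emph{poor} if $\mg_{v_j}(\tau_j)<\mu$ for some $j$. The weights $2^{-y(\tau)}$ are proportional to a product distribution on $[K]^\kappa$. In each coordinate some option has weight $1$, and each option of margin less than $\mu$ has weight at most $2^{1-A}$. Since $2^{-D}\le2^{-y}\le2^{1-D}$, we get
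\begin{equation}\label{eq:poor}
\sum_{\tau\text{ poor}}2^{-D(\tau)}\le\kappa K2^{1-A}\sum_\tau2^{-y(\tau)}\le\kappa K2^{2-A}\,\Omega\le\Omega/2 .
\end{equation}

Choose the integer $i$ with $1/16<2^{-i}\Omega\le1/8$. Then $3\le i\le\kappa A+4$, so $D(\tau)+i\le G$ for all $\tau$. Let $E_\tau$ be the event that
\[
g(\tau)\ge D(\tau)+i\qquad\text{and}\qquad g(\tau')\le D(\tau')+i-2\quad\text{for all }\tau'\ne\tau .
\]
These events are disjoint. By pairwise independence,
\[
\Pr[E_\tau]\ge2^{-D(\tau)-i}\bigl(1-2^{1-i}\Omega\bigr)\ge\tfrac34\,2^{-D(\tau)-i}.
\]
By \eqref{eq:poor}, with probability at least $\frac34\cdot\frac12\cdot\frac1{16}=\frac3{128}$, the event $E_\tau$ holds for some $\tau$ that is not poor.

Finally, $\score(\tau)=\mu(\kappa A+g(\tau)-y(\tau))$. On $E_\tau$ we have $g(\tau)-y(\tau)\ge i$, while $g(\tau')-y(\tau')<i-1$ for $\tau'\ne\tau$. So $\tau$ leads all other tuples by more than $2M_\ell$. If it is not poor, then $\val(\tau)=M_\ell$.
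\end{proof}

\subsection{Cutting a word into blocks}\label{sec:cut}

Put $k=\lceil3\log N\rceil$, $d=\lceil300\log N\rceil$ and $U=(d+1)11^d$. Thus $N\le U\le N^{O(1)}$. With $F$ as in \S\ref{sec:round} for this $U$, let
\[
B=F\lceil\log N\rceil^5,\qquad M=B^2,\qquad T=B^3,\qquad\Gamma=4(d+1)M,\qquad W=\Gamma^2 .
\]
All five numbers are $N^{O(\eps(N))}$. We consider words $x\in\Sigma^n$ with $N/2\le n\le N$ that are \emph{repeat-free}, meaning that their substrings of length $k$ are distinct.

\medskip\noindent
\textbf{Features.} As in \cite{OR}, we describe a window by the short substrings that it contains. Take a family of maps $\Sigma^k\to\{\pm1\}$ with bias $N^{-29}$. A seed $s_0$ of $O(\log N)$ bits selects $d$ members of the family through Lemma~\ref{lem:walk}, and together they form a map $\Psi:\Sigma^k\to\{\pm1\}^d$. Let $n_0=n-W-k+2$, and define
\[
v(p)=\sum_{i=p}^{p+W-1}\Psi\bigl(x[i,i+k)\bigr)\in\Z^d\qquad(p\in[n_0]).
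\]
Call $s_0$ \emph{admissible} for $x$ if the following hold for all $p,p'\in[n_0]$.
\begin{itemize}
\item[(F1)] If $|p-p'|\ge W$, some coordinate of $v(p)-v(p')$ has absolute value in $[\Gamma,10\Gamma]$.
\item[(F2)] If $|p-p'|\le T$, then $\|v(p)-v(p')\|_\infty\le M$.
\end{itemize}

\begin{lemma}\label{lem:features}
For every repeat-free $x$, at least half of the seeds $s_0$ are admissible.
\end{lemma}
\begin{proof}
Let $S$ be the coordinate of $v(p)-v(p')$ given by a uniform member of the family.

If $|p-p'|\ge W$, then $S$ is a signed sum of the values at $2W$ distinct points of $\Sigma^k$. Hence $\E S^2=2W+o(1)$ and $\E S^4\le12W^2+o(1)$. The Paley--Zygmund and Markov inequalities give
\[
\Pr[W\le S^2\le100W]\ge\tfrac1{12}-\tfrac1{50}-o(1)>\tfrac1{50}.
\]
By Lemma~\ref{lem:walk}, (F1) fails for this pair with probability at most $0.99^d\le N^{-3}$.

If $|p-p'|\le T$, then $S$ is a signed sum of the values at no more than $2T$ distinct points. Let $j=\lceil8\log N/\log B\rceil$. Comparing with independent signs term by term gives $\E S^{2j}\le(4jT)^j+N^{-29}(2T)^{2j}$. We have $4j\le\sqrt B$ and $(2B)^{2j}\le B^{3j}\le N^{25}$, so
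\[
\Pr[|S|>M]\le(4j/B)^j+N^{-29}(2B)^{2j}\le2N^{-4}.
\]
A union bound over pairs and coordinates completes the proof.
\end{proof}

\noindent
\textbf{Strengths.} Regard $v(p)$ as a point of the torus $(\Z/11\Gamma\Z)^d$. For $j=0,\dots,d$, partition the torus into the $11^d$ cubes of side $\Gamma$ of the standard grid shifted by $4Mj(1,\dots,1)$. There are $U$ cubes in all, and each point lies in $d+1$ of them. Let $\depth_\omega(v)$ be the $\ell_\infty$ distance in the torus from $v$ to the complement of the cube $\omega$. This function is $1$-Lipschitz, and it is positive exactly on $\omega$. The \emph{strength} of $\omega$ is
\[
c_\omega=\min\Bigl\{M,\ \max\bigl\{0,\ \max_{p\in[n_0]}\depth_\omega(v(p))-M\bigr\}\Bigr\}.
\]

A point has depth at most $2M$ in its cube of the $j$th grid only if one of its coordinates lies in $[4Mj-2M,4Mj+2M)$ modulo $\Gamma$. These $d+1$ intervals are disjoint, and there are only $d$ coordinates. Therefore
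\begin{equation}\label{eq:cover}
\text{every $v(p)$ lies in a cube of strength $M$.}
\end{equation}

In the rest of this subsection, $x$ and $x'$ are close, and $s_0$ is admissible for both. Primes denote quantities computed from $x'$. In \eqref{eq:close}, call $z_i=|w_0y_1\cdots w_{i-1}|+1$ the $i$th \emph{site}. An integer is \emph{$\ell$-far} if its distance from every site exceeds $\ell$. For a $2W$-far integer $p$, let
\[
\sigma(p)=\sum_{i:\,z_i<p}(|y'_i|-|y_i|).
\]
Thus $|\sigma(p)|\le e$, and $\sigma$ is constant between consecutive sites. The window that defines $v(p)$ has length $W+k-1$. If $p\in[n_0]$ is $2W$-far, this window lies inside a single $w_i$ in each of the two words, and so
\begin{equation}\label{eq:shift}
v(p)=v'(p+\sigma(p)),\qquad v'(p)=v(p-\sigma(p)).
\end{equation}
A deletion removes at most $k$ substrings of length $k$ and creates at most $k$. Hence Lemma~\ref{lem:words}(c) gives, for every $p\in[n_0]$,
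\begin{equation}\label{eq:near}
\|v(p)-v'(p)\|_\infty\le12ek\le M .
\end{equation}

\begin{lemma}\label{lem:sensitivity}
We have $\|c-c'\|_1<M/F$.
\end{lemma}
\begin{proof}
By \eqref{eq:near}, each strength changes by at most $12ek$. Suppose $c_\omega>c'_\omega$, and let $p$ maximize $\depth_\omega(v(p))$. This depth exceeds $M$, and by \eqref{eq:shift} the position $p$ is within $2W$ of a site. Choose at most $r(4W/T+1)$ sample positions in $[n_0]$ so that every position within $2W$ of a site is within $T$ of a sample. By (F2), $\omega$ contains $v(p_0)$ for a sample $p_0$. Each sample accounts for $d+1$ cubes. The case $c'_\omega>c_\omega$ is symmetric. Since $W/T=16(d+1)^2B$, we obtain
\[
\|c-c'\|_1\le12ek\cdot2r(d+1)(4W/T+1)=O(B\log^4N).
\]
On the other hand, $M/F\ge B\log^5N$.
\end{proof}

\noindent
\textbf{Blocks.} Let $Z$ be a set of cubes satisfying \eqref{eq:sandwich}. For $\omega\in Z$, the set $P_\omega=\{p:v(p)\in\omega\}$ is nonempty. By (F1), any two of its elements differ by less than $W$. Define
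\[
p_\omega=\min P_\omega,\qquad f(p)=|\{\omega\in Z:p_\omega\le p\}|\quad(p\in\Z),\qquad J=20(d+1)W+1 .
\]
For $j\in[N]$, the $j$th \emph{block} of $x$ consists of the letters $x_p$ with $\lfloor f(p)/J\rfloor=j-1$.

The function $f$ is nondecreasing and grows by at most $d+1$ at each step. So $x$ is the concatenation of its $N$ blocks, some of which are empty. By \eqref{eq:cover} and \eqref{eq:sandwich}, we have $f(p)>f(p-W)$ for every $p\in[n_0]$. Thus $f$ takes each value at most $3W$ times on $[n]$, and every block has length at most $3WJ$.

\begin{lemma}\label{lem:blocks}
If one set $Z$ satisfies \eqref{eq:sandwich} for both $c$ and $c'$, then the resulting sequences of blocks of $x$ and $x'$ agree outside $r$ intervals of length two.
\end{lemma}
\begin{proof}
Let $\omega\in Z$. Some $v(p)$ has depth greater than $M$ in $\omega$, and then $p\in P_\omega\cap P'_\omega$ by \eqref{eq:near}. Hence $|p_\omega-p'_\omega|<W$, and both $P_\omega$ and $P'_\omega$ lie within $2W$ of $p_\omega$. In particular,
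\begin{equation}\label{eq:rough}
f(p-W)\le f'(p)\le f(p+W)\qquad\text{for all }p .
\end{equation}
If $p_\omega$ is $6W$-far, then \eqref{eq:shift} applies throughout both sets, with the same shift, and gives $p'_\omega=p_\omega+\sigma(p_\omega)$.

Now let $p$ be $8W$-far. We claim that $p_\omega\le p$ if and only if $p'_\omega\le p+\sigma(p)$. When $|p_\omega-p|\le2W$, this follows from the last identity. Otherwise it follows from $|p_\omega-p'_\omega|<W$ and $|\sigma(p)|\le W$. Therefore
\begin{equation}\label{eq:exact}
f(p)=f'(p+\sigma(p))\qquad\text{for all $8W$-far }p .
\end{equation}

Let $I_i$ be the integer interval from $f(z_i-10W)$ to $f(z_i+10W)$. It has at most $J$ elements. Take a value $j$ outside all the $I_i$. Every $p$ with $f(p)=j$ is $10W$-far, and by \eqref{eq:rough} every $p'$ with $f'(p')=j$ is $9W$-far. By \eqref{eq:exact}, the map $p\mapsto p+\sigma(p)$ is a bijection from $\{p\in[n]:f(p)=j\}$ to $\{p'\in[n]:f'(p')=j\}$. It preserves order and letters. So two corresponding blocks are equal unless their range of $J$ values meets some $I_i$. Each $I_i$ meets at most two such ranges, and they are consecutive.
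\end{proof}

\subsection{Construction}\label{sec:code}

We now prove Theorem~\ref{thm:reduction}. Let $\chi$ be the map of Lemma~\ref{lem:color} for words of length at most $3WJ$. Number its values by $[Q]$, where $\log N\le Q\le N^{O(\eps(N))}$. Let $H:[Q]^N\to[R]$ be the given sketch.

We make the message repeat-free with a pseudorandom mask, as in \cite{CJLW}. A seed $s_{-1}$ of $O(\log N)$ bits selects $\zeta\in\{0,1\}^N$ from a family of bias $N^{-29}$, with signs read as bits. For $\mathfrak m\in\Sigma^n$, put $x_i=\mathfrak m_i+\zeta_i\bmod q$, and call $s_{-1}$ \emph{admissible} if $x$ is repeat-free. For $i<j$, the equality $x[i,i+k)=x[j,j+k)$ prescribes the $k$ linearly independent parities $\zeta_{i+l}\oplus\zeta_{j+l}$, $0\le l<k$. So it has probability at most $2^{-k}+N^{-29}$, and at least half of the seeds are admissible.

\medskip\noindent
\textbf{The code.} For $-1\le\ell\le h$, let $S_\ell=N^{O(1)}$ be the number of possible values of $s_\ell$. A message consists of a word $\mathfrak m\in\Sigma^n$ and indices $i_\ell\in[S_\ell/2]$. It is encoded as follows.
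\begin{itemize}
\item \emph{Mask.} Let $s_{-1}$ be the $i_{-1}$th admissible seed for $\mathfrak m$, and compute $x$.
\item \emph{Features.} Let $s_0$ be the $i_0$th admissible seed for $x$, and compute the strengths $c$.
\item \emph{Rounding.} For $\ell=1,\dots,h$ in turn, let $s_\ell$ be the $i_\ell$th admissible seed. Let $\rho$ be the first option at the root with margin $M_h$, and let $Z$ be its output.
\item \emph{Sketch.} Cut $x$ into blocks using $Z$. Apply $\chi$ to each block to get $a\in[Q]^N$.
\item \emph{Tag.} Write $(s_{-1},\dots,s_h,\rho,H(a))$ as a word $u$ of length $\lceil\log_q(RK\prod_\ell S_\ell)\rceil=O(\log^2N)$. Apply the map of Lemma~\ref{lem:color} for this length to $u$, and write the result with $O(\log\log N)$ letters. Repeat each of these letters $3e+1$ times to get a word $u^*$.
\end{itemize}
The codeword is $xuu^*$. The lengths of $u$ and $u^*$ depend only on $N$ and $R$, and we set $n=N-|u|-|u^*|$. There are enough admissible seeds at each step, by the estimate above and Lemmas~\ref{lem:features} and~\ref{lem:isolate}.

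\medskip\noindent
\textbf{Redundancy.} The codeword determines $x$ and the seeds. These determine $\mathfrak m$, then the lists of admissible seeds, and then the indices. So the encoder is injective, and the code has $q^n2^{-h-2}\prod_\ell S_\ell$ words. Its redundancy is at most
\[
\log R+\log K+h+O(\log\log N)=\log R+O(\log N/\log\log N).
\]

\noindent
\textbf{Decoding algorithm.} List the $O(N^t)$ words of length $N$ that are within $t$ $b$-edits of the received word. For each, try to extract a message as in the previous paragraph, and encode that message again. Return the message for which this reproduces the listed word.

\medskip\noindent
\textbf{Runtime.} The seeds are chosen one after another. Each has polynomially many values, and admissibility can be tested in polynomial time. All other steps, including the rounding on $U=N^{O(1)}$ coordinates, also take polynomial time. So the encoder and decoder run in time $\poly(N)$.

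\medskip\noindent
\textbf{Correctness.} Suppose that some word can be reached by at most $t$ $b$-edits from each of two codewords $xuu^*$ and $x'u'u'^*$. By Lemma~\ref{lem:words}(a) they are close. By Lemma~\ref{lem:words}(c), $\dist(u^*,u'^*)\le3e$ and $\dist(u,u')\le3e$. After $3e$ deletions, every run of $u^*$ is still present, and its original length is found by rounding up to a multiple of $3e+1$. Hence $u^*=u'^*$, and Lemma~\ref{lem:color} gives $u=u'$. By Lemma~\ref{lem:words}(b), $x$ and $x'$ are close.

The two codewords thus use the same seeds and the same option $\rho$. By Lemmas~\ref{lem:sensitivity} and~\ref{lem:stable}, they use the same set $Z$. By Lemma~\ref{lem:blocks}, $a$ and $a'$ agree outside $2t$ intervals of length two. Since $H(a)=H(a')$, we conclude that $a=a'$.

In particular, corresponding blocks have equal lengths, so they occupy the same positions in $x$ and $x'$. By Lemma~\ref{lem:words}(c) their distance is at most $3e$, and by Lemma~\ref{lem:color} they are equal. Hence $x=x'$, and the two codewords coincide. This proves Theorem~\ref{thm:reduction}. \qed

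\section{Efficient sketches for bursts}

\subsection{Any number of bursts}

The argument of Varshamov \cite{Varshamov} applies to bursts with little change.

\begin{lemma}\label{lem:varshamov}
For fixed $r$, there is an $(N,Q,r)$-sketch of size $(r-1)\log N+O(\log Q)$ that is computable in time $\poly(N,Q)$.
\end{lemma}
\begin{proof}
Let $H(a)=\sum_i\gamma_{i,a_i}\bmod p$, and order the variables $\gamma_{i,\cdot}$ by position. For each pair $a,a'$ that must be separated, $H(a)-H(a')$ is a nonzero linear form. If its last variable belongs to position $i$, then $a$ and $a'$ agree outside $\{i-1,i\}$ and $r-1$ further intervals of length two. There are at most $P=N^{r-1}Q^{4r}$ such forms. Take a prime $p\in(P,2P]$ and apply Lemma~\ref{lem:greedy}.
\end{proof}

Theorem~\ref{thm:all} follows from Theorem~\ref{thm:reduction} and Lemma~\ref{lem:varshamov} with $r=2t$.

\subsection{Four bursts}

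\begin{lemma}\label{lem:four}
If $\log N\le Q\le N^{o(1)}$, there is an $(N,Q,4)$-sketch, computable in time $\poly(N)$, of size
\[
2\log N+O\bigl((\log N)^{2/3}(\log Q)^{1/3}\bigr).
\]
\end{lemma}

\begin{proof}
The notation in this proof is independent of Section~3.

\medskip\noindent
\textbf{Positions and types.} Number the positions $4,\dots,N+3$. Put
\[
\nu=\bigl\lceil(\log N/\log Q)^{1/3}\bigr\rceil,\qquad L=\bigl\lceil(N+4)^{1/\nu^2}\bigr\rceil .
\]
Write an integer $0\le i\le N+3$ in base $L$ as $i=\sum_{0\le g,h<\nu}i_{g,h}L^{g\nu+h}$, and define
\[
u(i)=\Bigl(\sum_{h<\nu}i_{g,h}X^h\Bigr)_{0\le g<\nu}\in\Z[X]^\nu .
\]
We recover $i$ from $u(i)$ by the formula
\begin{equation}\label{eq:eval}
i=\sum_{g<\nu}L^{g\nu}\,u(i)_g\big|_{X=L}.
\end{equation}
The \emph{type} of position $i$ in the word $a$ is
\[
\iota(a,i)=\bigl(i\bmod5,\ (u(i)-u(i-s))_{s=1}^4,\ a_i\bigr).
\]
The difference $u(i)-u(i-1)$ is determined by the number of carries. So the set $I$ of types has at most $5\nu^8Q=Q^{O(1)}$ elements.

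\medskip\noindent
\textbf{Weights.} We extend functions on $I$ linearly to $\Z^I$. Let $\mathcal D$ be the set of nonzero vectors in $\Z^I$ with $\ell_1$ norm at most $16$, and let $P=|\mathcal D|^2=Q^{O(1)}$. Two applications of Lemma~\ref{lem:greedy} over $\mathbb Q$, first for $\alpha$ and then for $\beta$, give $\alpha,\beta:I\to\{0,\dots,P\}$ such that
\begin{itemize}
\item[(G1)] $\alpha(\Delta)\ne0$ for all $\Delta\in\mathcal D$;
\item[(G2)] $\alpha(\Delta)\beta(\Delta')\ne\alpha(\Delta')\beta(\Delta)$ for all linearly independent $\Delta,\Delta'\in\mathcal D$.
\end{itemize}
Put $\lambda(\Delta)=\alpha(\Delta)X+\beta(\Delta)$ and $c(\Delta)=\alpha(\Delta)L+\beta(\Delta)$. For $\Delta\in\mathcal D$, the polynomial $\lambda(\Delta)$ has exactly one real root, and independent vectors give different roots.

Fix a prime $p\in(200PN,400PN]$. Since $\log L/\log Q\to\infty$, we have $16P<L\le N$. Hence $0<|c(\Delta)|<p$ for all $\Delta\in\mathcal D$.

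A \emph{phase} $\phi\in\Z/5\Z$ divides the positions into \emph{cells} $\{j,\dots,j+4\}$ with $j\equiv\phi\pmod5$. The offset $o_\phi(\iota)\in\{0,\dots,4\}$ of a position in its cell depends only on its type $\iota$. For $\gamma:I\to\F_p$ and $\Delta\in\mathcal D$, define
\[
\theta_\phi(\Delta)=\frac{\gamma(\Delta)+2\sum_{\iota}\Delta_\iota\,c(\iota)\,o_\phi(\iota)}{c(\Delta)}\in\F_p .
\]
We choose $\gamma$ so that
\begin{itemize}
\item[(G3)] for every $\phi$ and all linearly independent $\Delta,\Delta'\in\mathcal D\cap\{0,\pm1\}^I$, the difference $\theta_\phi(\Delta)-\theta_\phi(\Delta')$ is not congruent to an integer in $[-3N,3N]$.
\end{itemize}
Such $\Delta,\Delta'$ have a $2\times2$ minor equal to $\pm1$ or $\pm2$, so they remain independent modulo $p$. Each difference is therefore a nonconstant affine form in $\gamma$. There are at most $5P$ forms, with $6N+1$ forbidden values each, so Lemma~\ref{lem:greedy} applies.

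\medskip\noindent
\textbf{The sketch.} Write $\iota_i=\iota(a,i)$, and let $\langle\cdot,\cdot\rangle$ be the standard bilinear form on $\Z[X]^\nu$. The sketch consists of
\begin{align*}
H_0(a)&=\sum_i\alpha(\iota_i),\\
H_1(a)&=\sum_i\lambda(\iota_i)\,u(i),\\
H_{2,\phi}(a)&=\sum_i\lambda(\iota_i)\,\bigl\langle u(i-o_\phi(\iota_i)),\,u(i-o_\phi(\iota_i))\bigr\rangle\qquad(\phi\in\Z/5\Z),\\
H_3(a)&=\sum_i\bigl(c(\iota_i)\,i^2+\gamma(\iota_i)\,i\bigr)\bmod p .
\end{align*}
Changing eight letters changes $H_0$ by $O(P)$. It changes each of the $\nu(\nu+1)$ integer coefficients of $H_1$ by $O(PL)$, and each of the $2\nu$ coefficients of $H_{2,\phi}$ by $O(P\nu^2L^2)$. We store each integer modulo a number just above the corresponding bound. For words that differ in at most eight positions, equality of the stored values then implies exact equality. As $\nu^2\log L\le\log N+O(\nu^2)$, the total size is
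\[
2\log N+O\bigl(\nu^{-1}\log N+\nu^2\log Q\bigr),
\]
which is the claimed bound.

\medskip\noindent
\textbf{Correctness.} Suppose that $a\ne a'$ have equal sketches and agree outside four intervals of length two. Each interval is split between two cells for exactly one phase, so some phase $\phi$ splits none of them. The cells of this phase on which $a$ and $a'$ differ start at distinct integers $j_1,\dots,j_s$, where $1\le s\le4$.

Let $\Delta_l$ be the indicator vector of the types of $a$ in the $l$th of these cells, minus that of $a'$. It lies in $\mathcal D\cap\{0,\pm1\}^I$. Put $\Lambda_l=\lambda(\Delta_l)$ and $u_l=u(j_l)$. The sum of the $\Delta_l$ has norm at most $16$, so $H_0$ and (G1) give $\sum_l\Delta_l=0$.

For a position $i$ in the $l$th cell, $u(i)-u_l$ depends only on the type of $i$. Since $\sum_l\Delta_l=0$, these terms cancel in $H_1(a)-H_1(a')$. Using also $H_{2,\phi}$, we obtain
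\begin{equation}\label{eq:moments}
\sum_l\Lambda_l=0,\qquad\sum_l\Lambda_lu_l=0,\qquad\sum_l\Lambda_l\langle u_l,u_l\rangle=0 .
\end{equation}
It follows that, for every $m\in[s]$,
\[
\sum_{l\ne m}\Lambda_l\,\langle u_l-u_m,u_l-u_m\rangle=0 .
\]
Let $\xi$ be a real number that is not a root of any $\Lambda_l$. The values $\Lambda_l(\xi)$ sum to zero, so both signs occur. Suppose that one sign occurs only at $l=m$. The last identity then forces each $u_l-u_m$ to vanish on a real interval around $\xi$. So $u_l=u_m$ as vectors of polynomials, which contradicts $j_l\ne j_m$.

Therefore $s=4$, and exactly two of the $\Lambda_l(\xi)$ are positive for every such $\xi$. Let $\xi$ cross the root of $\Lambda_1$. By (G2), the sign of $\Lambda_l(\xi)$ changes exactly when $\Delta_l=\pm\Delta_1$. The number of positive values stays the same, so some $\Delta_l$ equals $-\Delta_1$. After renumbering, we have
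\[
\Delta_2=-\Delta_1,\qquad\Delta_4=-\Delta_3 .
\]

Put $c_l=c(\Delta_l)$ and $\theta_l=\theta_\phi(\Delta_l)$. Applying \eqref{eq:eval} to the middle equation of \eqref{eq:moments} gives
\begin{equation}\label{eq:linear}
c_1(j_1-j_2)+c_3(j_3-j_4)=0 .
\end{equation}
The $l$th cell contributes $c_l(j_l^2+\theta_lj_l)$ to $H_3(a)-H_3(a')$, plus a term that is linear in $\Delta_l$ and does not involve $j_l$. These last terms cancel, and so
\[
c_1(j_1-j_2)(j_1+j_2+\theta_1)+c_3(j_3-j_4)(j_3+j_4+\theta_3)\equiv0\pmod p .
\]
Since $c_1(j_1-j_2)$ is nonzero modulo $p$, equation \eqref{eq:linear} turns this into
\[
j_1+j_2-j_3-j_4\equiv\theta_3-\theta_1\pmod p .
\]
The left side lies in $[-3N,3N]$, so (G3) shows that $\Delta_3=\pm\Delta_1$. Exchanging the indices $3$ and $4$ if necessary, we may assume $\Delta_3=\Delta_1$. Then $j_1+j_2=j_3+j_4$, while \eqref{eq:linear} gives $j_1-j_2=j_4-j_3$. Hence $j_1=j_4$, a contradiction.
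\end{proof}

Theorem~\ref{thm:two} follows from Theorem~\ref{thm:reduction} with $t=2$ and Lemma~\ref{lem:four}, because $\log Q=O(\eps(N)\log N)$.

\section{Future work and open questions}

By Theorem~\ref{thm:reduction}, better sketches for bursts of substitutions over alphabets of size $N^{o(1)}$ give better codes for edits, with the same leading coefficient. We end with three questions.
\begin{enumerate}
\item For $t\ge3$ and $Q=N^{o(1)}$, is there an $(N,Q,2t)$-sketch of size $(t+o(1))\log N$? This would determine the leading coefficient for every fixed number of deletions. It would also settle the corresponding problem for substitutions over every fixed alphabet.
\item Can two deletions be corrected with redundancy $2\log N+O(\log\log N)$, or even $2\log N+O(1)$?
\item Can redundancy $(2+o(1))\log N$ be achieved in nearly linear time, or with a systematic encoder? Ours is not systematic, because the seeds carry part of the message.
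\end{enumerate}

\begin{thebibliography}{99}\small
\setlength{\itemsep}{0pt}
\bibitem{AKS} M. Ajtai, J. Koml\'os, and E. Szemer\'edi. Deterministic simulation in LOGSPACE. \emph{STOC}, 1987.
\bibitem{AGHP} N. Alon, O. Goldreich, J. H{\aa}stad, and R. Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures \& Algorithms}, 3, 1992.
\bibitem{Behrend} F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA}, 32, 1946.
\bibitem{BGZ} J. Brakensiek, V. Guruswami, and S. Zbarsky. Efficient low-redundancy codes for correcting multiple deletions. \emph{IEEE Trans. Inf. Theory}, 64, 2018.
\bibitem{BWHV} Q. D. Bui, S. Wang, M. Hagiwara, and V. K. Vu. Seed recycling: Explicit codes for mixed synchronization errors matching the leading term of the Gilbert--Varshamov bound. arXiv:2610.15631, 2026.
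\bibitem{CJLW} K. Cheng, Z. Jin, X. Li, and K. Wu. Deterministic document exchange protocols, and almost optimal binary codes for edit errors. \emph{FOCS}, 2018.
\bibitem{EnGad} E. En Gad. Polynomially larger deletion codes by linear hashing of substring counts. arXiv:2609.19493, 2026.
\bibitem{GS} R. Gabrys and F. Sala. Codes correcting two deletions. \emph{IEEE Trans. Inf. Theory}, 65, 2019.
\bibitem{GSY} R. Gabrys, S. Singhvi, and E. Yaakobi. Making every edit count: Efficient binary edit correction at the Gilbert--Varshamov bound. arXiv:2611.04023, 2026.
\bibitem{GH} V. Guruswami and J. H{\aa}stad. Explicit two-deletion codes with redundancy matching the existential bound. \emph{SODA}, 2021.
\bibitem{GL} V. Guruswami and R. Li. Polynomial time decodable codes for the binary deletion channel. \emph{IEEE Trans. Inf. Theory}, 65, 2019. arXiv:1705.01963.
\bibitem{Haeupler} B. Haeupler. Optimal document exchange and new codes for insertions and deletions. \emph{FOCS}, 2019.
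\bibitem{HS} B. Haeupler and A. Shahrasbi. Synchronization strings: Codes for insertions and deletions approaching the Singleton bound. \emph{STOC}, 2017.
\bibitem{Holenstein} T. Holenstein. Parallel repetition: Simplifications and the no-signaling case. \emph{STOC}, 2007.
\bibitem{HLW} S. Hoory, N. Linial, and A. Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.}, 43, 2006.
\bibitem{KORW} G. Kindler, R. O'Donnell, A. Rao, and A. Wigderson. Spherical cubes and rounding in high dimensions. \emph{FOCS}, 2008.
\bibitem{Lev66} V. I. Levenshtein. Binary codes capable of correcting deletions, insertions, and reversals. \emph{Soviet Physics Doklady}, 10, 1966.
\bibitem{Lev02} V. I. Levenshtein. Bounds for deletion/insertion correcting codes. \emph{ISIT}, 2002.
\bibitem{MT} F. McSherry and K. Talwar. Mechanism design via differential privacy. \emph{FOCS}, 2007.
\bibitem{NN} J. Naor and M. Naor. Small-bias probability spaces: Efficient constructions and applications. \emph{SIAM J. Comput.}, 22, 1993.
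\bibitem{OR} R. Ostrovsky and Y. Rabani. Low distortion embeddings for edit distance. \emph{J. ACM}, 54, 2007.
\bibitem{Raz} R. Raz. A counterexample to strong parallel repetition. \emph{FOCS}, 2008.
\bibitem{Ruzsa} I. Z. Ruzsa. Solving a linear equation in a set of integers I. \emph{Acta Arith.}, 65, 1993.
\bibitem{SGB} J. Sima, R. Gabrys, and J. Bruck. Syndrome compression for optimal redundancy codes. \emph{ISIT}, 2020.
\bibitem{SRB} J. Sima, N. Raviv, and J. Bruck. Two deletion correcting codes from indicator vectors. \emph{IEEE Trans. Inf. Theory}, 66, 2020.
\bibitem{VV} L. G. Valiant and V. V. Vazirani. NP is as easy as detecting unique solutions. \emph{Theoret. Comput. Sci.}, 47, 1986.
\bibitem{Varshamov} R. R. Varshamov. Estimate of the number of signals in error correcting codes. \emph{Dokl. Akad. Nauk SSSR}, 117, 1957.
\bibitem{VT} R. R. Varshamov and G. M. Tenengolts. Codes which correct single asymmetric errors. \emph{Avtomatika i Telemekhanika}, 26, 1965.
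\bibitem{XC} H. Xie and Z. Chen. Explicit edit codes via multicoloring. arXiv:2611.16835, 2026.
\bibitem{Yek} S. Yekhanin. Nonlinear fixed-distance codes via real lifts of moment configurations. arXiv:2610.19960, 2026.
\bibitem{YD} S. Yekhanin and I. Dumer. Long nonbinary codes exceeding the Gilbert--Varshamov bound for any fixed distance. \emph{IEEE Trans. Inf. Theory}, 50, 2004.
\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:words}}\label{app:words}

\begin{proof}
(a) The reverse of a $b$-edit is a $b$-edit, so $x'$ is obtained from $x$ by at most $2t$ of them. Apply them one at a time, maintaining a factorization \eqref{eq:close} of $x$ and the current word. At each step, merge the replaced substring with all factors $y'_i$ that it meets or contains. This adds at most one pair of factors. It moves at most $b$ letters from the $w_i$ into the $y_i$, and it increases $\sum_i|y'_i|$ by at most $b$.

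(b) It suffices to cancel a single common last letter $\sigma$. Take a factorization of $x\sigma$ and $x'\sigma$ with $s$ minimal, so that $w_1,\dots,w_{s-1}$ are nonempty and no pair $y_i,y'_i$ consists of two empty words. If $w_s$ is nonempty, drop its last letter. If $w_s$ is empty and both $y_s$ and $y'_s$ are nonempty, drop the last letter of each. In the remaining case we may assume that $y'_s$ is empty, $y_s=y\sigma$ and $w_{s-1}=w\sigma$. Replace $w_{s-1}$ by $w$ and $y_s$ by $\sigma y$.

(c) The factorization \eqref{eq:close} matches all but at most $e$ letters of $x$ to equal letters of $x'$, preserving order and moving each by at most $e$ positions. At most $2e$ letters in $[i,j)$ are matched to positions outside $[i,j)$. The other matched letters of $x[i,j)$ form a common subsequence of length at least $j-i-3e$.
\end{proof}

\end{document}
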